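\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{An open set of diffeomorphisms with no SRB measure and no physical measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least five, and for all large $r$ including $r=\infty$, we construct a nonempty open set of $C^r$ diffeomorphisms none of which has an SRB measure or a physical measure. Almost every orbit converges to one of uncountably many adding machines, and each of these has a basin of zero volume. This disproves Palis' conjecture on the density of systems with physical measures.
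\end{abstract}

\section{Introduction}

Let $f$ be a $C^2$ diffeomorphism of a closed connected manifold $M$. An invariant probability $\mu$ is an \emph{SRB measure} if it has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. Its entropy then equals the integrated sum of its positive exponents \cite{LY}. It is \emph{physical} if $\frac1n\sum_{i<n}\delta_{f^i(x)}\to\mu$ for a set of points $x$ of positive Lebesgue measure.

Palis \cite{Pal} conjectured that, for a $C^r$ dense set of systems, almost every orbit converges to one of finitely many attractors, each carrying a physical measure. With this in view Mi, Cao and Yang \cite{MCY} asked how abundant SRB measures are, and constructed them for attractors with a H\"older invariant splitting and weak hyperbolicity. We show that even the existence of a single such measure is not a dense property.

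\begin{theoremalph}\label{A}
For every $d\ge5$ there is $r_0$ such that, if $\dim M=d$ and $r_0\le r\le\infty$, then $\mathrm{Diff}^r(M)$ contains a nonempty open set $\mathcal U$ in which no diffeomorphism has an SRB measure or a physical measure.
\end{theoremalph}

\begin{remark}
The conclusion holds for every element of $\mathcal U$. We do not compute $r_0$, and we prove nothing for small $r$ or for $d\le4$.
\end{remark}

A compact invariant set is \emph{transitive} if it is the $\omega$-limit set of one of its points.

\begin{corollary}\label{C}
No $f\in\mathcal U$ has a transitive set that attracts a set of positive Lebesgue measure.
\end{corollary}

The closest earlier results are the following.
\begin{itemize}
\item SRB measures exist under many forms of non-uniform hyperbolicity. See \cite{ABV,MCY,BLT} for invariant splittings and \cite{Bur,BOB} for $C^\infty$ maps. Their abundance away from homoclinic tangencies is proved in \cite{CMY}. In dimension one, hyperbolicity is dense \cite{KSS}.
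\item Individual smooth maps without physical measures are known \cite{HK}, and generic homeomorphisms have none \cite{AA}.
\item Infinitely many sinks occur on locally residual sets \cite{New} and in locally generic families \cite{Ber}; see \cite{MT} for recent progress. Bonatti, Li and Yang \cite{BLY} found locally residual sets without topological attractors. None of these results rules out a dense set of systems with physical measures.
\end{itemize}

The proof constructs an attracting fixed point for a renormalization scheme. A small periodic ball visits each region many times, in tight clusters and in carefully chosen linear and nonlinear positions. A smooth perturbation is almost polynomial on each cluster, and its contributions cancel. The return map is thus a better copy of the original map than the map itself. A volume expansion argument controls all other orbits.

The cancellation is inspired by dynamical decoupling in quantum control \cite{VK,BGT}, and the self-reproduction by the constructions of G\'acs \cite{Gac} and of \cite{DRS}. Prescribed dynamics were realized by renormalization in \cite{Tur,BGH}. The difference here is that the realization survives all small perturbations, at all levels at once. It gives the following description.

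\begin{theoremalph}\label{B}
The set $\mathcal U$ can be chosen so that every $f\in\mathcal U$ has pairwise disjoint compact invariant sets $K_{\underline\omega}$, indexed by the sequences $\underline\omega$ in a finite alphabet, with these properties.
\begin{enumerate}
\item Each $K_{\underline\omega}$ is an adding machine and an intersection of trapping regions.
\item Lebesgue almost every orbit converges to some $K_{\underline\omega}$.
\item The basin of each $K_{\underline\omega}$ has zero Lebesgue measure.
\item Every ergodic measure $\mu$ is carried by some $K_{\underline\omega}$, or by a fixed saddle or source, or satisfies $\int\log|\det Df|\,d\mu>0$.
\end{enumerate}
\end{theoremalph}

Section 2 contains the algebra of the cancellation. Section 3 builds the model. Section 4 studies its perturbations and proves the theorems.

\section{Words that cancel their own errors}

Fix $d\ge5$. The integer $r$ will be chosen in Section 4, depending only on $d$. Let $\gamma=2^{-n}$ with $n$ large. \emph{Bounded} means independently of $n$, and $a\lesssim b$ means $a\le\gamma^{-o(1)}b$ as $n\to\infty$. Constants $C$ depend only on $d$, while constants $C'$ may also depend on $r$. This distinction matters in exponents. We write $g^*X=(Dg)^{-1}X\circ g$.

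\subsection{Primitives and errors}

The coordinates $x_3,x_4,x_5$ of $\R^d$ will store counters, and the others are called \emph{free}. Showing only the coordinates that change, put
\begin{gather*}
K_m:x_2\mapsto x_2\exp\frac{(\gamma x_1)^{m+1}}{m+1},\qquad Q:x_2\mapsto x_2+x_1^2,\\
J:(x_1,x_2)\mapsto\frac{(x_1,x_2)}{1+\gamma x_1}.
\end{gather*}
We use boundedly many \emph{primitives}, closed under inversion, of three kinds.
\begin{itemize}
\item \emph{Local} primitives act on the free coordinates. They are the orientation preserving affine maps that are bounded together with their inverses, the scalings of free coordinates by $\gamma^k$ with $k\le C$, and $K_m,Q,J$. The identity is the \emph{idle} primitive.
\item \emph{Swaps} are the rotations by $\pm\pi/2$ in the planes $(x_1,x_i)$, $i=3,4,5$.
\item \emph{Crossings} act as the identity on $\R^d$ and move to the next or the previous vertex of an underlying cyclic graph. The other primitives keep the vertex.
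\end{itemize}
Every bounded orientation preserving affine map with bounded inverse is a bounded word in these.

A word $w$ is read from left to right and defines a map $g_w$. The maps of its prefixes are its \emph{frames}. A \emph{relation} is a word that returns to its initial vertex and has $g_w=\id$. We call $w$ \emph{tame} if every frame $G$ is a composition of boundedly many affine maps and maps $K_m^{\pm1},Q^{\pm1},J^{\pm1}$, and if
\[
\|G\|_{C^k}=O(1),\qquad \|(DG)^{-1}\|_{C^k}=O(\gamma^{-C})
\]
on every fixed ball, for every $k$. Inverses of tame words, such as expanding scalings, are applied only to sets with bounded image. All estimates for them are understood after transport to that image.

Suppose that each primitive $c$ carries, at each vertex, a polynomial vector field $X_c$ of bounded degree and norm at most $\gamma^{-C}$. We call $X_c$ its \emph{error} and think of $c$ as replaced by $c\circ(\id+X_c)$. The first order error of a word is defined by
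\[
\err(c)=X_c,\qquad \err(ww')=\err(w)+g_w^*\err(w').
\]
Write $X\approx X'$ if $\|X-X'\|_{C^r}\lesssim\gamma^{r-C}$ on every fixed ball. By Taylor expansion in $\gamma$, the pull-back of an error by a tame frame is $\approx$ a polynomial field of bounded degree and norm at most $\gamma^{-C}$.

The words constructed below depend on the bound for the degrees, but not on the errors. The constructions are nested a number of times that does not depend on $r$, and each opens at most $C$ scalings at a time. This is why the exponents $C$ do not depend on $r$.

\subsection{Inverses}

\begin{lemma}\label{tree}
For every $R$ there is a rooted tree of bounded size and depth three with the following properties. Each edge carries a tame word, which consists of affine primitives or is a single $K_m$. If $G$ runs over the maps of the paths from the root to the nodes, the root included, then $\sum G^*X\approx0$ for every polynomial field $X$ of degree at most $R$ and norm at most $\gamma^{-C}$.
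\end{lemma}

\begin{proof}
Put $R'=R+r+4$. Consider the fields of degree at most $R'+1$ whose divergence has mean zero on all spheres centred at $0$. The average of such a field over $SO(d)$ is radial with zero flux, so it vanishes. Hence $0$ lies in the relative interior of the convex hull of the operators $O^*$, $O\in SO(d)$, on this rational subspace. Rational rotations are dense, so $0$ is a rational convex combination of finitely many of these operators. Clearing denominators, and multiplying by the inverse of one rotation, gives a list $O_1=\id,O_2,\dots$ with $\sum O_a^*=0$ on the subspace.

It remains to find affine maps $A_\nu^\pm$ and integers $m(\nu)$ such that the divergence of
\[
Z=X+\sum_{m\le R'}K_m^*\Big(X+\sum_{m(\nu)=m,\ \pm}(A^\pm_\nu)^*X\Big)
\]
has zero spherical means up to degree $R'$. The higher terms will be $\approx0$, and the nodes will be $O_a$, $K_mO_a$ and $A_\nu^\pm K_{m(\nu)}O_a$.

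Take a point $p$, a positive basis $v_1,\dots,v_d$ and a small real $\theta$. Let $\mu$ be the coordinate along $v_1$, and put
\[
A^\pm(x)=p+x_3v_3+\gamma^4\Big(\pm\frac{x_1v_1}{1\pm\theta}\pm x_2v_2+\sum_{i\ge4}x_iv_i\Big).
\]
The first component of $(A^+)^*X+(A^-)^*X$ is $2\theta\gamma^{-4}\mu(X(p+x_3v_3))$ plus a bounded polynomial of degree at most $\deg X$. Moreover
\begin{equation}\label{div}
\dv K_m^*W=(\dv W)\circ K_m-\gamma(\gamma x_1)^m\,W_1\circ K_m .
\end{equation}
So $\dv Z$ is the sum of a main term
\[
-2\gamma^{-3}\sum_\nu\theta_\nu(\gamma x_1)^{m(\nu)}\mu_\nu\big(X(p_\nu+x_3v_{3,\nu})\big)
\]
and a remainder. If $X$ is homogeneous of degree $i$, the part of degree $j$ of the remainder is $O(\gamma^{(j-i)^+})$, together with its derivatives in the $\theta_\nu$.

The maps $X\mapsto\mu(X(p+x_3v_3))$ span all maps $X\mapsto\ell(X)x_3^k$, where $\ell$ is a functional of the homogeneous part of degree $i$ and either $i>k$ or $k=0$. Indeed, scaling $v_3=v$ isolates the coefficients $\mu(\partial_v^kX(p))$. They all vanish only if $\partial_v^kX(p)$ is parallel to $v$ for all $p$ and $v$. For $k=0$ this gives $X=0$. In general $\Pi(v)=\partial_v^{k+1}X(p)$ then equals $q(v)v$, and the range of $D\Pi(v)$ is parallel to $v$. Hence $q=0$ and $\deg X\le k$.

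Only even $j$ contribute to spherical means. For each $i\le R$ and even $j\le R'$, let $k\le j$ be the largest even integer with $k<i$ or $k=0$, and put $m=j-k$. Then $m\le(j-i)^++2$, and $x_1^mx_3^k$ has positive spherical mean. Thus a fixed finite family of indices $\nu$, with $\theta_\nu=O(\gamma)$, cancels any given remainder of the stated size. The remainder depends on $\theta$, so we obtain an equation $\theta=\gamma\Phi(\theta)$ with $\Phi$ bounded in $C^1$. The contraction principle solves it.
\end{proof}

\begin{lemma}\label{inverse}
Every tame word $w$ has a word $w^-$, of length $O(|w|)$, such that $ww^-$ and $w^-w$ are relations with error $\approx0$.
\end{lemma}

\begin{proof}
Let $c$ be a tame primitive, $\bar c$ its inverse, and $k=c\bar c$. For each edge word $u$ of the tree, let $\bar u$ be the reversed word of inverse primitives. Put $k'=k\prod_uu\bar u$. Its error is $\approx$ a polynomial whose degree is bounded independently of the tree, and we choose the tree for that degree.

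Run $k'$ at the root. Whenever the factor $u$ leads to a child of the current node, run $k'$ recursively at that child before continuing with $\bar u$. The resulting relation has error $\sum G^*\err(k')\approx0$ and begins with $k$. Let $k^-$ be the rest of it. Set $c^-=\bar ck^-$ and $\bar c^-=k^-c$, and invert words letter by letter.
\end{proof}

\begin{lemma}\label{synth}
Let $k$ be a tame relation whose error is $\approx X$, a polynomial of degree at most $R$. Let $\mathcal W$ be a linear map, of norm at most $\gamma^{-C}$, from such fields to polynomial fields of bounded degree. Then some tame relation of length $O(|k|)$ has error $\approx\mathcal WX$.
\end{lemma}

\begin{proof}
Errors of relations can be added, negated and pulled back, by means of $kk'$, $k^-$ and $uku^-$. Let $\Theta=2\,\id$. The operator $\prod_{i=1}^R(\Theta^*-2^{i-1})$ sends $X$ to a nonzero multiple of the constant field $X(0)$. Translating first gives $X(p)$. Every bounded matrix is a difference of two bounded matrices with positive determinants and bounded inverses, and a scaling multiplies constant fields by a power of $1/\gamma$. So we obtain $\ell(X)v$ for every vector $v$ and every functional $\ell$ of norm at most $\gamma^{-C}$.

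The shears $x_2\mapsto x_2+x_1^{j+1}$ are bounded words in $Q$ and affine maps. Indeed $x_2\mapsto x_2+x_1x_3$ is obtained by polarization, and its commutator with $x_3\mapsto x_3+x_1^j$ raises the degree by one. Pulling a constant field back by a shear gives the fields $\mu(x)^jv$ with $\mu(v)=0$. These span the divergence-free polynomial fields \cite{And}.

Finally let $\phi$ be a polynomial. Choose a divergence-free polynomial field $W$ with $W_1\approx-\gamma^{-1}\phi\circ K_0^{-1}$, truncating the series at a sufficiently high order. By \eqref{div}, $\dv K_0^*W\approx\phi$. Subtracting such a field reduces the general case to the divergence-free one.
\end{proof}

\subsection{Corrected words}

Let $T_i$ be the unit translation of $x_i$, let $D_i$ double $x_i$, and let $E_{ik}$ add $x_i$ to $x_k$. Let $\Lambda=\lambda\,\id$, where $\lambda\ge\gamma^C$ is a power of $\gamma$ fixed in Section 3. We may admit $\Lambda^{\pm1}$ as further primitives. Put
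\[
\mathcal B=\{\id,T_i^{\pm1},D_i^{\pm1},E_{ik}^{\pm1},Q^{\pm1},J^{\pm1},\Lambda\}.
\]

\begin{proposition}\label{correct}
Let $b$ be an element of $\mathcal B$, a swap or a crossing, going from a vertex $v$ to a vertex $v'$. There is a tame word $\hat b$ of length $O(n)$, with map $b$, such that
\begin{equation}\label{cob}
\err(\hat b)\approx b^*Y_{v'}-Y_v .
\end{equation}
Here $Y_v$ is a polynomial field of bounded degree that depends linearly on the errors at $v$, and not on $b$. Moreover:
\begin{enumerate}
\item $\hat b$ contains crossings only if $b$ is a crossing, and $\hat\Lambda$ can be made to end with any given bounded tame word for $\Lambda$;
\item if the errors of the local primitives $c$ at $v$ have the form $X_v+c^*X'_v$, then \eqref{cob} can be achieved for every local primitive, with degree bounds that do not depend on that primitive;
\item the words $\hat b$ without crossings, and their inverses, can be given a common length.
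\end{enumerate}
\end{proposition}

\begin{proof}
Choose words for the $T_i$ and for $\Theta=2\,\id$, with errors $X_i$ and $X_\Theta$. Consider the relations expressing $T_iT_k=T_kT_i$ and $\Theta\circ T_i=T_i^2\circ\Theta$, and suppose first that their errors vanish. The first ones give $T_i^*X_k-X_k=T_k^*X_i-X_i$. Hence $X_i=T_i^*Y-Y$ for a polynomial field $Y$. The second ones show that $X_\Theta-(\Theta^*Y-Y)$ is invariant under translations, hence constant. Adding a constant to $Y$ makes it zero.

Extend this $Y$ to a linear function $Y_v$ of arbitrary errors. The defects in \eqref{cob} for $T_i$ and $\Theta$ vanish whenever the errors of these relations do. So the defects are fixed linear functions of those errors, and Lemma \ref{synth} supplies relations that cancel them. This gives $\hat T_i$ and $\hat\Theta$.

Now let $w$ be a word with map $b$, and let $X$ be its defect in \eqref{cob}. If corrected words for $S$ and for $S'=b\circ S\circ b^{-1}$ are available, the relation $\hat Sw(\hat S')^-w^-$ has error $\approx S^*X-X$. Suppose that $S$ ranges over a fixed set with no nonzero invariant polynomial field. Then $X$ is a fixed linear function of these errors, and we cancel it by a relation placed before $w$. We apply this in the following order.
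\begin{itemize}
\item For $D_i$, $E_{ik}$, swaps and crossings, use $S=T_1,\dots,T_d,\Theta$.
\item For $Q$, use the $T_i$ and $\mathrm{diag}(2,4,2,\dots,2)$. Each $S'$ is an integer affine map.
\item For $J$, use $E_{12}$ and the $T_i,D_i$ with $i\ge2$. They commute with $J$, except that $T_2$ is conjugated to $x_2\mapsto x_2+1-\gamma x_1$. This map is a tame word of length $O(n)$ in $T_2,E_{12}^{-1},D_1^{\pm1}$. An invariant field has the form $a(x_1)\partial_1$, and invariance under $E_{12}$ gives $a=0$.
\end{itemize}
For $\Lambda$, the relation $w\hat\Theta^{\log_2(1/\lambda)}$ has error $\approx X$, so we place its inverse before $w$. This also proves (1).

For (2), let $c$ be tame; expanding scalings are then handled by inversion. The word $c\,\id^-$ has error $\approx X_v-c^*X_v$. Its defect is $Y'-c^*Y'$, where $Y'=X_v+Y_v$. When $c$ is a unit translation or the doubling of the free coordinates, this defect is the error of the relation $c\,\id^-\hat c^-$. These errors determine $Y'$ modulo fields that do not depend on the free coordinates and have no component along them. Such fields are invariant under all local primitives. So Lemma \ref{synth} cancels the defect for every $c$.

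For (3), let $q$ be the length of the relation $\id\,\id^-$, whose error is $\approx0$. Choose a relation $k$ with error $\approx-X_{\id}/q$. Then $\id\,k^q$ also has error $\approx0$, and its length is prime to $q$. These two relations pad any word, at its beginning, to any larger length beyond a bounded threshold.
\end{proof}

\subsection{Tags}

To run a word deterministically we must record the current position in it, and the errors will depend on that record. We therefore attach a \emph{tag}, a string of bits, to each position between consecutive primitives. Assume that each error is a sum of terms, each polynomial of degree less than $r$ in the tag of one adjacent position. Let $\err_0$ denote the error computed with all tags zero.

\begin{lemma}\label{tags}
Let $|w|=O(n)$. There are $q=n^{O(1)}$ and tags of length $O(\log n)$ on
\[
w^\sharp=w(w^-w)^q
\]
such that $\err(w^\sharp)\approx\err_0(w)$. The tags are zero at the two ends, and nonzero and distinct elsewhere. They depend only on $|w|$ and $|w^-|$.
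\end{lemma}

\begin{proof}
We use a variant of Prouhet's construction. Let $b_+=|w|+|w^-|+2$ and $b_-=b_++1$. Choose positive integers $a_\pm=n^{O(1)}$ with $a_+b_+^r-a_-b_-^r=1$. For $1\le i\le b_+$, let $C_i^\pm$ consist of the nonzero binary codes of the tuples $(\pm,a,t_0,\dots,t_r)$, where $0\le a<a_\pm$, $t_k\in\mathbb Z/b_\pm$ and $\sum t_k=i$. Each entry occupies its own field of bits. A monomial of degree at most $r$ omits some field $t_k$, so its sum over $C_i^\pm$ does not depend on $i$. Also $|C_i^+|-|C_i^-|=1$.

Let $\mathsf O$ and $\mathsf E$ be the sets of nonzero vectors of odd and of even weight in $\{0,1\}^{r+1}$. For $k\in\{0,1\}^{r+1}$ and a code $u$, put $k\otimes u=(k_0u,\dots,k_ru)$. Differences of order $r+1$ kill every polynomial $p$ of degree at most $r$. Hence $\sum_{\mathsf O}p(k\otimes u)=p(0)+\sum_{\mathsf E}p(k\otimes u)$. The pairwise disjoint sets
\[
\mathsf A_i=\mathsf O\otimes C_i^+\cup\mathsf E\otimes C_i^-,\qquad
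\mathsf B_i=\mathsf E\otimes C_i^+\cup\mathsf O\otimes C_i^-
\]
therefore satisfy $\sum_{\mathsf A_i}p=p(0)+\sum_{\mathsf B_i}p$, and $\sum_{\mathsf B_i}p$ does not depend on $i$.

Let $q=|\mathsf B_i|$. Give each interior position of $w$ its own set $\mathsf A_i$, and each interior position of $w^-$ its own set $\mathsf B_i$. Give each of the two kinds of junction its own set $\mathsf B_i$. A position has the same frame in every pass. So the total error is $\err_0(w)$ plus the error of $ww^-$ for the errors summed over $\mathsf B_1$. The latter is $\approx0$.
\end{proof}

\section{A model that reproduces itself}

Fix balls $B_1\subset\dots\subset B_{10}$ centred at $0$. Their radii depend only on $d$, and each is much larger than the previous one.

\subsection{Steps and their approximation}

A \emph{step} is the time-one map of a vector field supported in $B_{10}$, taken from a family that is bounded in every $C^k$. For a small dyadic $\kappa$, let $\mathcal A$ be the alphabet obtained from $\mathcal B$ on replacing $J$ by $J_0=J^{\kappa/\gamma}$. The map $J_0$ does not depend on $n$.

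\begin{lemma}\label{approx}
There are a ball $B_*$ and $\kappa$, depending only on $d$, with the following property. For every $m_0$, every step is $\gamma^{m_0}$-close in $C^{r+1}(2B_{10})$ to a word in $\mathcal A$ of length $\lesssim1$. The frames $G$ of this word map $2B_{10}$ into $\frac12B_*$, and $\|G\|_{C^k}+\|(DG)^{-1}\|_{C^k}\lesssim1$ for every $k$.
\end{lemma}

\begin{proof}
It suffices to obtain the bounds $O(\gamma^{-C\delta(k+1)})$ for each $\delta>0$.

We first approximate shears, following \cite{BOC}. For $i,k\in\{2,3,4\}$, let $E_{ik}(p)$ add $p(x_1)x_i$ to $x_k$. For $p=-1$, $\frac12$ or $x_1$ this is a fixed word. Products of such maps add the functions $p$, and commutators multiply them. So an arithmetic formula of depth $D$ for $p$ gives a word of length $C^D$. Suppose that all subformulas are bounded. Then each frame is a product of $O(D)$ bounded elementary matrices and a bounded word. Conjugating by $O(D)$ halvings of $x_2,x_3,x_4$ keeps the frames in a fixed ball, and Markov's inequality bounds their $k$-th derivatives by $O(C^{(k+1)D})$. A commutator with a translation now gives $x_2\mapsto x_2+p(x_1)$.

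To any precision $\gamma^{m_1}$, a bounded real constant has such a formula of depth $O(\log n)$, and so has the cosine of a small argument. Doubling the angle $O(\delta n)$ times, and writing rotations as products of shears, we approximate the maps $x\mapsto x+v\cos(\zeta\cdot x+\theta)$ with $v\perp\zeta$, $|v|\le1$ and $|\zeta|\le\gamma^{-\delta}$. These bounds determine $B_*$. Choose $\kappa$ so that $|\kappa x_1|<\frac1{10}$ on $B_*$.

For divergence-free $W'$, the divergence of $J_0^*W'$ is $3\kappa(1+\kappa x_1)W_1'\circ J_0$. So, on a large cube, the field generating the step is $W+J_0^*W'$ with $W,W'$ smooth and divergence-free. Make them periodic by cutting off potentials, and truncate their Fourier series at frequency $\gamma^{-\delta}$. The error is smaller than any power of $\gamma$. We get a sum of $O(\gamma^{-d\delta})$ fields whose flows we can approximate. Apply a splitting method of high order \cite{Yos}, with time step $\gamma^{C\delta}$ for a suitable $C$. For order $p$ its error is $O(\gamma^{\delta p})$, and its partial products stay close to the true flow. Take $p$ large.
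\end{proof}

A \emph{magnifier} is a product of $O(n)$ steps, each doubling some coordinates near a given centre. A \emph{localized step} is the flow of a field supported in a box with sides at least $\gamma^C$, the field being bounded once the box is rescaled. It is a step conjugated by a magnifier, which can be supported in any given neighbourhood of the box of size independent of $n$. Magnifiers, their inverses and localized steps are called \emph{blocks}.

Fix an odd smooth field $v$ on $\R$ that equals $y$ on $[0,\frac12]$, is positive on $(0,1)$ and vanishes on $[1,\infty)$. Let $\varphi^\tau$ be its flow.

\begin{lemma}\label{flat}
Let $t$ be large, $\tau_i\in[0,1]$ and $|y_{i+1}-\varphi^{\tau_i}(y_i)|\le t^{-3}$ for $i<t$. Then $\prod_{i<t}(\varphi^{\tau_i})'(y_i)\ge ct^{-2}$. If all $\tau_i=1$ and $|y_t|\le0.9$, the product is at least $ce^t$. Here $c>0$ is a constant.
\end{lemma}

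\begin{proof}
Let $\Phi=\log(|v|+t^{-2})$ for $|y|\ge\frac12$, extended by a constant in between. For $|y|\ge\frac12$ we have $|v'|\le C|v|^{1/2}$. Hence $v'-d\Phi/d\tau\ge-C/t$ everywhere along the flow. The function $\Phi$ is $O(t)$-Lipschitz with oscillation $2\log t+O(1)$, and summing gives the first claim. In the second case all but boundedly many steps take place where $v(y)=y$.
\end{proof}

\subsection{The clock}

Put $L=\gamma^{-3}$. Suppose that a word $s(l)$ in $\mathcal B$ is given for each $l\in\mathbb Z/9L$. These words have a common length $P\lesssim\gamma^{-1}$, and boundedly many of them are distinct. We define a clock with three counters $l,z,j$ that executes $s(0),s(1),\dots$ cyclically on a point $\xi\in\R^d$, the \emph{data}.

\emph{The outer word.} Its vertices are the pairs $(l,\nu)$ with $0\le\nu<P$, and $\Lambda^{\pm1}$ are admitted as primitives. The letter $b$ at place $\nu$ of $s(l)$ is executed by $(\hat b\,\hat c)^\sharp$, where $c$ is the forward crossing and $\hat\Lambda$ ends with $\Lambda$. An idle step is inserted before every primitive, and Lemma \ref{tags} is applied to all the resulting positions.

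By Proposition \ref{correct}(3), these words have the same length, tags and crossings for all $b$. The counter $z$ runs through the positions of $P$ consecutive such words. The counter $l$ moves whenever a crossing passes between $\nu=P-1$ and $\nu=0$. The next outer primitive $a(l,z)$ is determined by $s(l)$ and $z$. The value $z$ is recorded by a number $t(z)\in[0,1]$ whose digits are the current $\nu$ followed by the tag.

\emph{The inner word.} Its vertices are the pairs $(l,z)$. The outer primitive $a$ is executed by $(\hat a\,\hat c)^\sharp$, where now $c$ advances $z$; an outer crossing counts as idle in $\hat a$. Here $\hat\Lambda$ ends with the following \emph{tail}. Contract the free coordinates by $\lambda$. Then, for $i=3,4,5$, swap $x_1$ with $x_i$, contract $x_1$ by $\lambda$, and swap back.

The counter $j$ runs through the positions of the inner word. We take one copy of this counter for each $\omega$ in a set $\Omega$ with $n^{O(1)}$ elements, specified below. The number $t(j)\in[0,1]$ records $\omega$ and the tag. Finally $t(l)=l/9L$.

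One \emph{tick} performs one inner primitive, which is determined by $a(l,z)$ and $j$. For each $\omega$ the states $q=(l,z,j)$ form a single cycle, of length $\lesssim\gamma^{-4}$. The data stay bounded while a letter is executed. The gaps between the values of $t(l)$, $t(z)$, $t(j)$ are at least $1/N_3$, $1/N_4$, $1/N_5$, where $N_3=9L$, $N_4\lesssim\gamma^{-1}$ and $N_5\lesssim1$.

\begin{proposition}\label{echo}
The clock can be chosen so that the following holds. Suppose that the error of each tick is a sum of polynomial fields of degree less than $r$ and total norm at most $\gamma^{-C}$, each inserted before or after the primitive, and of two kinds:
\begin{itemize}
\item[(A)] fields that are polynomial of degree less than $r$ in the current $t(j)$. They depend arbitrarily on $(l,z)$ and on which swap or crossing is performed, but not on which local primitive is performed;
\item[(B)] fields that are polynomial of degree less than $r$ in the current $t(z)$. They depend arbitrarily on $l$, $j$, $a(l,z)$ and the change of $l$ during the tick.
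\end{itemize}
Then, in each copy $\omega$, the error accumulated while a letter $b$ is executed is $\approx b^*Y_{v'}-Y_v$. The polynomial fields $Y_v$ are attached to the outer vertices and depend linearly on the errors.
\end{proposition}

\begin{proof}
Terms (A) satisfy the hypothesis of Proposition \ref{correct}(2). By that proposition and Lemma \ref{tags}, they add up over each inner word to an expression \eqref{cob}. These expressions telescope along the outer word.

Terms (B) add up over an inner word to a field that is $\approx$ a polynomial. Its degree is at most some $R$ that does not depend on the outer primitives, by Proposition \ref{correct}(2). We build the outer words for this $R$. The field depends on the outer vertices, on the current outer primitive and on the next one, and polynomially on the two adjacent tags. Because of the inserted idle steps, the error of a pair (idle, $a$) does not depend on the primitive that follows the pair. So Proposition \ref{correct} and Lemma \ref{tags} apply to the outer word as well.
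\end{proof}

\subsection{The model map}

Let $h=\gamma^{C_1}$, where $C_1$ depends only on $d$ and is chosen in Section 4. Put $\varrho=h\gamma^4$ and $\lambda=h^2/\varrho$. The state $q$ with data $\xi$ is represented by the point
\[
p(q)+h^2\xi,\qquad p(q)=h\,\big(t(l)e_3+t(z)e_4+t(j)e_5\big).
\]
Put $\varrho_i=h/(100N_i)$ for $i=3,4,5$, and $\varrho_i=\varrho$ otherwise. The \emph{core} of $q$ is the box $\{|x_i-p_i(q)|\le2\varrho_i\}$. It is much larger than the region occupied by bounded data. The model has four parts, applied in the order: funnel, entry, machine, clamp. We describe the last two first.

\paragraph{The machine.} This part is supported in $B_1$. Auxiliary information is stored by translating the point to one of boundedly many \emph{symbols}, which are points of the $(x_1,x_2)$-plane.

An \emph{$i$-gate}, for $i=3,4,5$, first multiplies $x_1$ and $x_i$ by $1/h$ about each symbol. The points with symbol $u$ and counter value $t$ then lie in a small box around $u+te_i$, on the \emph{rail} $u+\R e_i$. The other two counters remain at scale $h$. The gate permutes these boxes by translations, or rotates them by $\pm\pi/2$ in the $(x_1,x_i)$-plane, and then undoes the magnification. Any injective rule on pairs (symbol, counter value) needs $O(N_i)$ volume preserving blocks with sides at least $\gamma^4$. To move a box, lift it to a spare rail within its own slab, carry it along that rail, and put it down.

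A tick consists of the following operations.
\begin{enumerate}
\item A 3-gate loads the name of $s(l)$ into the symbol, and a 4-gate loads $a(l,z)$.
\item A 5-gate loads the local primitive to be performed, possibly idle. It is applied, and a 5-gate unloads it.
\item A 5-gate loads the swap to be performed, if any. One gate for each $i$ performs it when required, and a 5-gate unloads it.
\item The names of $a(l,z)$ and $s(l)$ are unloaded.
\item A 5-gate loads the required change of $z$. A 4-gate makes this change and loads the required change of $l$. A 3-gate makes that change, and a 4-gate unloads it. A 5-gate clears the symbol and advances $j$.
\end{enumerate}
A local primitive is applied by $O(n)$ blocks centred at its symbol and supported where the free coordinates are within $O(\varrho)$ of it. For $K_m$, $J$ and affine maps, the free data are magnified to size $\gamma$, where the primitive becomes a bounded product of steps. For $Q$ the coordinate $x_2$ is magnified only to size $\gamma^2$. Scalings use localized steps of size $O(\varrho)$, and the contraction by $\lambda$ is linear on $\varrho B_9$. The machine acts exactly as the tick on bounded data. On a whole core it still changes the counters correctly.

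\paragraph{The clamp.} On a cube containing $B_2$ this is a product of increasing maps of the coordinates, and it is supported in $B_3$. Call \emph{marks} the values $p_i(q)$. The $i$-th map has the following properties.
\begin{itemize}
\item It is the identity within $\varrho_i$ of the marks.
\item It sends the $3\varrho_i$-neighbourhood of each mark into its $\frac32\varrho_i$-neighbourhood.
\item Its slope is at least $\gamma^C$, and at least $\gamma^{-C_2}$ wherever the image is farther than $\frac32\varrho_i$ from all marks. Here $C_2$ can be as large as we like, and $C$ does not depend on it.
\end{itemize}
For a free coordinate, push the whole interval towards $0$ by localized steps centred at $0$, one at each dyadic scale. For a counter, magnify the coordinate by $1/h$ and push the exterior towards the extreme marks in the same way. Then apply $\varphi^1$, rescaled to the middle third of each gap, $O(n)$ times. Push the two outer $35\%$ of each gap towards its ends, and undo the magnification. Lemma \ref{flat} gives the slope estimates.

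\paragraph{The funnel.} It begins with a step $G_0$ that is supported in $B_7$, is the identity on $B_2$, and maps $B_6$ into $B_3$.

Next take the grid of cubical cells of side $n^{-3}$ centred at $n^{-3}\mathbb Z^d$. Let $\mathcal Q\subset\frac12B_4$ be a cube made of cells and containing $2B_3$. In each coordinate, consider the intervals $I$ of length $n^{-3}/2$ centred at the walls. Apply $\varphi^1$, rescaled to $I$, $3n$ times. Then apply $\varphi^1$, rescaled to the middle half of $I$,
\[
t=\gamma^{-2}
\]
times. The fields are cut off in the other coordinates, so that they are unchanged near $\mathcal Q$ and are supported in $B_4$. We call this the \emph{spreading}.

Removing the middle quarters of the intervals $I$ leaves one cube in each cell, its \emph{capsule}. By Lemma \ref{flat}, the Jacobian of the spreading is
\begin{equation}\label{spread}
\ge\gamma^C\ \text{everywhere},\qquad \ge cn^{-2d}\ \text{on }\mathcal Q,\qquad \ge e^t\gamma^C
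\end{equation}
at points whose image lies in $\mathcal Q$ outside the capsules. For the second bound, note that a coordinate moved by the second flow has gained the factor $ce^{3n}\ge ct^2$ from the first. The same bounds hold along pseudo-orbits with small enough polynomial errors. Let $\Omega$ be the set of cells of $\mathcal Q$ that are disjoint from $B_1$. Their capsules are called \emph{selected}.

\paragraph{The entry.} Let $q_\omega$ be a state in the copy $\omega$, specified below, at which a tail begins. Let $R_*$ be twice the radius of $B_8$. The entry maps the capsule $\omega$ affinely onto a box centred at $p(q_\omega)+R_*\varrho e_1$. The first side of this box is comparable to $\varrho n^{-3}$, and the others equal $\varrho/2$.

To do this, first contract each selected capsule within its cell. Then translate all of them into $B_2\setminus B_1$, along thin tubes in $\mathcal Q$ that avoid the cells meeting $B_1$. Next magnify $x_1$ inside $B_1$ by a small constant times $1/\varrho$. Move the capsules into place by volume preserving blocks supported in $B_2$, and undo the magnification. All blocks other than this magnification, together with their magnifiers, avoid a fixed neighbourhood of $0$ that contains the magnified cores. The entry uses $n^{O(1)}$ blocks and is the identity on the cores.

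\subsection{The self-describing word}

Let $m$ be a magnifier supported in $B_8$ with $m\circ\Lambda=\id$ near $B_7$. Let $\rho$ be a radial step that is the identity on $B_5$ and maps $B_9$ into the interior of $B_6$. We take its field to point inwards and to be nonzero on $B_9\setminus B_5$. A \emph{reset} is the letter $\Lambda$ followed by the words of Lemma \ref{approx} for $m$ and $\rho$. A \emph{stage} is the word for a block, or for $n^{O(1)}$ blocks, followed by a reset. So a stage has length $\lesssim1$.

We now write the model as a sequence of stages, forming a word $\mathbf H$ in $\mathcal A$. We must arrange that $\mathbf H$ is also the word $s(0)s(1)\cdots s(9L-1)$ executed by the clock, with $J_0$ spelled as $J^{\kappa/\gamma}$.

Four parts of the model treat the $9L$ values of $l$ separately: the loading of $s(l)$, the swap with $x_3$, the unloading of $s(l)$, and the treatment of the gaps in the clamp of $x_3$. We write each as a loop with $L$ rounds. In round $i$, the blocks intended for $l=bL+i$, $0\le b<9$, are applied at the fixed positions $x_3=b/9$. Then a volume preserving step translates $x_3$ by $-1/9L$ on a large region. One more step after the loop undoes the accumulated translation. The result is the intended product of blocks. (The clamp then also treats a gap beyond the last mark, which is harmless because the exterior was pushed in first.) Each round is one stage.

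The change of $l$ needs only boundedly many blocks: translate the rail, and carry the last box to the other end. So everything outside the four loops forms five words, each of length $\lesssim\gamma^{-2}$, with one stage for each block. Pad each of the five to exactly $L$ letters, using resets and fewer idle letters than a reset has. We may assume that the last one ends with a reset. Thus $\mathbf H$ has nine sections, each with $L$ items. An item is a letter in the five explicit sections and a round in the four loops. Let $s(bL+i)$ be the $i$-th item of section $b$, padded with idle letters to length $P$.

Let $u_i\in\mathcal A^5$ list the $i$-th letters of the five explicit sections. As the name of $s(bL+i)$ we use the pair $(b,u_i)$. The $i$-th round of every loop depends only on $u_i$, so this name does determine $s(bL+i)$.

There is no circularity. The boundedly many possible rounds depend only on $L$ and on the set of names. They determine $P$ and the tables of the 4-gates and 5-gates. These in turn determine the explicit sections, and hence the $u_i$. Finally, $q_\omega$ is the state at which the very last tail begins in the execution of the last letter $\Lambda$ of $\mathbf H$. Its position is known in advance.

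Let $\Psi$ be the composition of the exact blocks, with $\rho$ inserted at the end of each stage. It is a diffeomorphism supported in $B_{10}$. On bounded data it performs one tick.

\section{The dynamics of the perturbations}

A \emph{realization} $F$ of $\mathbf H$ is a family of $C^r$ embeddings $F_e=e\circ(\id+X_e)$ of $B_*$, one for each occurrence $e$ of a letter in $\mathbf H$. Put $\|F\|=\max_e\|X_e\|_{C^r}$. We also write $F$ for the composition of the $F_e$, called the \emph{cycle map}. Let $\eta=\gamma^{m_0/2}$, where $m_0$ is the exponent of Lemma \ref{approx}. It is chosen last, and no exponent $C$ or $C'$ depends on it.

\subsection{Renormalization}

Fix $\omega\in\Omega$. Let $q_e$ be the state at which the clock begins to execute $e$, and let $k_e$ be the number of ticks until it begins the next letter $e'$. Given small polynomial fields $Y_e$, put
\[
\chi_e(\xi)=p(q_e)+h^2(\xi+Y_e(\xi)),\qquad (\mathcal R_\omega F)_e=\chi_{e'}^{-1}\circ F^{k_e}\circ\chi_e .
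\]
If $F$ is replaced by $\Psi$ and $Y=0$, this gives exactly the letters of $\mathbf H$.

\begin{proposition}\label{renorm}
There is $r$, depending only on $d$, with the following property for large $m_0$ and $n$. If $\|F\|\le\eta$, then for every $\omega$ there are fields $Y_e$ of size at most $\gamma^{-C'}\eta$ such that $\|\mathcal R_\omega F\|\le\eta$.
\end{proposition}

\begin{proof}
We compare $F$ with the exact steps. The unperturbed prefix at a given letter consists of all preceding exact steps, followed by a frame from Lemma \ref{approx}. The discrepancy between a step and its word is an extra error of size $\gamma^{m_0-C'}$.

\emph{The errors of one tick.} Fix a letter of $\mathbf H$. If it lies in a 4-gate or in the clamp of $x_4$, put $\tau=t(j)$. Otherwise put $\tau=t(z)$. The corresponding counter is at scale $h$ at this moment. Keep the symbol and the other counters fixed, and regard the prefix $G$ as a function of $(\xi,\tau)$. We claim that $G$ and $\gamma^C(D_\xi G)^{-1}$ are functions of $(\gamma\xi,\gamma\tau)$ with $C^{r+1}$ norms $\lesssim1$.

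There are two cases. The localized steps of the gates, of the counter clamps and of the spreading have sides at least $\gamma^4$. Their frames, and the inverses of their derivatives, therefore have $k$-th derivatives $\lesssim\gamma^{-C_0(k+1)}$. For the frames themselves the bound is $\gamma^{-C_0k}$. Here $C_0$ depends only on $d$, and not on $h$. At the start of such a block, the points in question form a cluster of size $O(h)$, on which the block as a whole is affine. So the claim holds there if $C_1\ge C_0+10$, which fixes $C_1$. Every other step acts affinely on the cluster, whose size stays $O(\gamma)$, or is one of the steps that apply $K_m^{\pm1}$, $Q^{\pm1}$ or $J^{\pm1}$ at size $\gamma$. For these steps the claim follows from Lemma \ref{approx}.

The first order contribution of the letter is $(D_\xi G)^{-1}X_e\circ G$. By the claim and Taylor's formula, it differs in $C^r$ by $\lesssim\gamma^{r-C}\|F\|$ from a polynomial of degree less than $r$ in $(\xi,\tau)$. This polynomial has norm $\lesssim\gamma^{-C}\|F\|$. For letters that come after the local primitive, we take $\xi$ to be the data after that primitive.

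The 4-gates never see the name of the local primitive, because operation 2 unloads it at once. The other letters see $z$ only through its tag, through $a(l,z)$ and through the change of $l$. So, after division by $\|F\|$, the polynomials are of the kinds (A) and (B). There are at most $\gamma^{-C}$ letters and ticks. By Proposition \ref{echo}, the total first order error of the new letter $e$ is $e^*Y_{e'}-Y_e$, up to $\lesssim\gamma^{r-C}\|F\|$. The charts $\chi_e$ remove this term.

\emph{Higher order terms.} Now let $G$ run over the prefixes from the domain $B_*$ of the new letter. They satisfy $\|DG\|\lesssim\gamma$ and $\|(DG)^{-1}\|\lesssim\gamma^{-C}$. Up to the charts, the new letter is $e$ composed with the maps $G^{-1}\circ(\id+X)\circ G$. Each of these is $\id+G^*X+O(\gamma^{-C'}\|F\|^2)$ in $C^r$.

When we compose them, the first order terms add up, with an error $O(\gamma^{-C'}\|F\|^2)$ in $C^{r-1}$. The same holds for the $r$-th derivative, except for the terms containing $D^rX$, which are evaluated at slightly different points. Each such term is at most $\|(DG)^{-1}\|\,\|DG\|^r\|F\|\lesssim\gamma^{r-C}\|F\|$. Altogether
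\[
\|\mathcal R_\omega F\|\lesssim\gamma^{r-C}\|F\|+\gamma^{-C'}\big(\|F\|^2+\gamma^{m_0}\big).
\]
Choose $r>C+1$, and then $m_0>2C'+2$.
\end{proof}

\subsection{The remaining orbits}

Let $B_5^-$ be the ball whose radius is one less than that of $B_5$. A \emph{shell} is a copy of $B_7\setminus B_5^-$ at a boundary between two stages.

\begin{proposition}\label{global}
For suitable $C_2$ and large $m_0$ and $n$, every realization with $\|F\|\le\eta$ has the following properties.
\begin{enumerate}
\item Each stage maps $B_7$ into $B_6$, and the image contains $B_5^-$.
\item $F$ maps each core into the core of the next state, and $\Jac F\ge\gamma^{C'}$ on $B_7$. If $x\in B_6$, then $F(x)$ lies in a core or $\Jac F(x)\ge2$.
\item A point in a core of the copy $\omega$ enters, within $\lesssim\gamma^{-1}$ iterates, the ball $B_7$ of $\mathcal R_\omega F$ at some boundary between stages.
\item There is a fixed compact set $A\subset B_6\setminus B_5$ such that every point $x$ of a shell does one of the following.
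\begin{itemize}
\item[(a)] Within three cycles it passes through a selected capsule $\omega$. It is then carried to the set $A$ of $\mathcal R_\omega F$, at the start of the cycle of $\mathcal R_\omega F$. The total Jacobian is at least $\gamma^{C'}$. It is at least $4$ if $x\in A$ at the start of the cycle of $F$.
\item[(b)] Within three cycles it reaches $B_6$ at the start of a cycle, with Jacobian at least $e^t\gamma^{C'}$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
Each stage is $\gamma^{-C'}\eta$-close in $C^1$ to its blocks followed by $\rho$. The blocks preserve $B_7$, which gives (1). The cores are mapped correctly by $\Psi$, with margins and Lipschitz bounds that are powers of $\gamma$. Hence they are mapped correctly by $F$.

We next estimate Jacobians. The perturbation changes the product of the Jacobians along a pseudo-orbit by a factor close to $1$. For the spreading we use \eqref{spread}. After $G_0$, only $\rho$ acts outside $B_4$, and the proof of Lemma \ref{flat} bounds the Jacobian of its iterates from below by $\gamma^C$.

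Every other block preserves volume or belongs to one of boundedly many groups: $G_0$, a magnification, the local primitives, the contraction of the capsules, or the clamp. Within each group, the partial compositions and their inverses are $\gamma^{-C'}$-Lipschitz. So each group is $C^1$-close to its exact version. This gives $\Jac F\ge\gamma^{C'}$. The corresponding bound for the part before the clamp does not depend on $C_2$.

Let $x\in B_6$. After the spreading it lies in $\mathcal Q$. If it is outside the capsules, \eqref{spread} gives $\Jac F(x)\ge2$. If it is in a selected capsule, it is sent to a core. Otherwise it remains in $B_2$ until the clamp. The clamp then sends it to a core or contributes the factor $\gamma^{C-C_2}$. A large $C_2$ gives (2).

For (3), note that a reset is executed at least once in every $\lesssim\gamma^{-1}$ ticks. Consider the last tail in the execution of its letter $\Lambda$. Each contraction in this tail acts on free coordinates of size at most $2\varrho$, because the clamp has just been applied. So after the tail the data lie in $[-3,3]^d\subset B_9$, whatever they were before. What remains of the execution of $\Lambda$ consists of crossings, which act on bounded data as the identity up to a small error. The rest of the reset is then executed correctly and leads into $B_6$.

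For (4), a point of a shell stays outside $B_4$ until a cycle starts. After $G_0$ it is outside $B_2$. After the spreading it is in a selected capsule, or in $\mathcal Q$ outside the capsules, or outside $\mathcal Q$. The second case is (b). In the third case the entry, the machine and the clamp do not move it. It then starts the next cycle in $B_6\setminus B_3$, and this time one of the first two cases occurs. Points of $A$ fall into the first two cases at once.

In the first case, the entry and the tail turn the capsule into a box of data near $R_*e_1$, with sides comparable to $n^{-3},1,\dots,1$. This box lies outside the support of $m$. Let $A$ be the image under $\rho$ of a fixed closed neighbourhood of it in $B_9\setminus B_8$. For $x\in A$, the Jacobian is at least $cn^{-2d}n^{3(d-1)}\ge4$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{B}]
Take the time-one map of a gradient flow on $M$, for a Morse function with a single local minimum. Identify $B_{10}$ with a small trapping ball around the sink. Modify the map inside a slightly larger ball, obtaining a diffeomorphism $g$ that is the identity on $B_7$ and maps $B_{10}$ into $B_8$. We can do this so that all orbits of the basin still enter $B_{10}$. Put $f_0=\Psi\circ g$.

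Let $\mathcal U$ be a small $C^r$ neighbourhood of $f_0$, and let $f\in\mathcal U$. Every orbit of $f$ enters $B_6$ or converges to a fixed saddle or source, and the latter orbits form a null set. By continuity, $f|_{B_7}$ satisfies (2) and (3) of Proposition \ref{global}, and its renormalizations, with $Y=0$, have norm at most $\eta$. Intersecting $\mathcal U$ with the smoother diffeomorphisms treats all higher regularities.

By Proposition \ref{renorm}, each $\underline\omega=(\omega_1,\omega_2,\dots)\in\Omega^{\mathbb N}$ defines realizations $F_k=\mathcal R_{\omega_k}\cdots\mathcal R_{\omega_1}f$. The cycle map of $F_k$ on $B_7$ is conjugate to the return map of $f$ on a periodic trapping ball $D_k\subset M$. Its iterates during one period are disjoint, because distinct states have disjoint cores. Their diameters tend to zero, because the prefixes at each level have derivative $\lesssim\gamma$. So the orbits of the balls $D_k$ intersect in an adding machine $K_{\underline\omega}$. Different sequences give disjoint sets. This proves (1).

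At each level, the points of $B_6$ that never enter a core form a forward invariant set on which the injective cycle map has Jacobian at least $2$. This set is null. All other points enter the next level, by Proposition \ref{global}(3). There are countably many cycle maps in all, so (2) follows. An ergodic measure that is carried by some level, but by no ball of the next level, lives on such a set. It therefore has positive mean logarithmic Jacobian. This proves (4).

It remains to prove (3). Fix $\underline\omega$, and let $\mathcal S$ be the basin of $K_{\underline\omega}$. Measuring in the coordinates of $F_k$, let $a_k$ be the volume of $\mathcal S\cap A$ at the start of the cycle. Let $b_k$ be the sum of the volumes of $\mathcal S$ in all the shells. Both are bounded in $k$.

A point of $\mathcal S$ that follows alternative (a) must use the capsule $\omega_{k+1}$. Consider a point that follows (b). It then spends some number $i\ge0$ of cycles with Jacobian at least $2$, and one more cycle to enter a core. After $\lesssim\gamma^{-1}$ further cycles it has entered a ball $B_7$ of $F_{k+1}$ at a boundary between stages. At its first such entry it is not in the image of the preceding ball, since the maps are injective and the point started outside the cores. By Proposition \ref{global}(1), it is then in a shell of $F_{k+1}$. The total Jacobian is at least
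\[
2^i\exp\big(t-\gamma^{-1-o(1)}\big),\qquad t=\gamma^{-2}.
\]
We change variables and sum over the initial shell, over $i$ and over the entry time. This gives
\[
a_k\le\tfrac14a_{k+1}+e^{-t/2}b_{k+1},\qquad b_k\le\gamma^{-C'}a_{k+1}+e^{-t/2}b_{k+1}.
\]
So the bounded sequence $x_k=a_k+\gamma^{C'+1}b_k$ satisfies $x_k\le x_{k+1}/2$, and therefore vanishes.

An orbit in $\mathcal S\setminus K_{\underline\omega}$ lies, at some time, outside the orbit of some $D_k$. It later makes a first entry into level $k+1$, and this happens in a shell. Hence $\mathcal S\setminus K_{\underline\omega}$ is null.

Finally, let $c_k$ be the largest volume occupied by $K_{\underline\omega}$ in the domain of a letter of $F_k$. Each letter is visited once per tick, so $\lesssim\gamma^{-4}$ times in one cycle of the clock. The prefixes have derivative $\lesssim\gamma$. They have Jacobian $\lesssim h$, because the data have size $O(h^2)$ along an unmagnified counter and the frames distort this by at most $\gamma^{-C_0}$. Thus $c_k\lesssim\gamma^{-4}h\,c_{k+1}$, so $c_k\le c_{k+1}/2$. The sequence $c_k$ is bounded, so it vanishes, and $K_{\underline\omega}$ is null.
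\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $f\in\mathcal U$ has a physical measure $\mu$. By Theorem \ref{B}(2), almost every point whose empirical measures tend to $\mu$ converges to some $K_{\underline\omega}$. That set must carry $\mu$, so it is the same for all these points. This contradicts Theorem \ref{B}(3).

Suppose that $f$ has an SRB measure. By the entropy formula and Ruelle's inequality \cite{Rue}, it has an ergodic component $\mu$ whose entropy is positive and equals the sum of its positive exponents. Ruelle's inequality for $f^{-1}$ then gives $\int\log|\det Df|\,d\mu\le0$. Adding machines and fixed points have zero entropy, so this contradicts Theorem \ref{B}(4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
A transitive set that attracts a set of positive measure contains some $K_{\underline\omega}$, by Theorem \ref{B}(2) and minimality. Its dense forward orbit enters every trapping region around $K_{\underline\omega}$, so the set equals $K_{\underline\omega}$. This contradicts Theorem \ref{B}(3).
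\end{proof}

\end{document}
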